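\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\def\A{\mathbb A}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\Gm{\mathbf G_m}\def\oF{\overline{\mathbb F}_p}\def\oX{\overline X}\def\oY{\overline Y}
\def\cA{\mathcal A}\def\cG{\mathcal G}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cV{\mathcal V}
\def\cW{\mathcal W}\def\cX{\mathcal X}\def\wX{\widetilde{\mathcal X}}
\def\ba{\mathbf a}\def\bb{\mathbf b}\def\kS{\mathfrak S}\def\un{\mathbf 1}
\def\CH{\mathrm{CH}}\def\cl{\mathrm{cl}}\def\RR{\mathrm R}\def\Fr{\mathrm{Fr}}
\def\GL{\mathrm{GL}}\def\Gal{\mathrm{Gal}}\def\ab{\mathrm{ab}}

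\begin{document}

\title[The integral Tate conjecture for Fermat varieties]{Kloosterman sheaves and the integral Tate conjecture for Fermat varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a product of Fermat hypersurfaces over a finite field, every geometrically trivial $\ell$-adic cohomology class of degree $2c$ and twist $c$ is algebraic, provided that $\ell$ does not divide the degrees. In particular, the strong integral Tate conjecture holds at these primes, in all codimensions, for diagonal hypersurfaces of odd dimension. Over $\oF$, we deduce that the $\ell$-adic Abel--Jacobi maps of these varieties are onto for all $\ell\neq p$. The cycles come from the determinants of Kloosterman sheaves.
\end{abstract}
\maketitle

\section{Introduction}

This article is about the construction of algebraic cycles, of arbitrary dimension and codimension, on varieties over finite fields.

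\subsection{Geometrically trivial classes}

Let $X$ be a smooth projective variety over a finite field $\F$ of characteristic $p$, set $\oX:=X_{\oF}$, and fix a prime $\ell\neq p$. There is an exact sequence
\begin{equation}
\label{HS}
0\to H^1(\F,H^{2c-1}(\oX,\Z_\ell(c)))\to H^{2c}(X,\Z_\ell(c))\to H^{2c}(\oX,\Z_\ell(c))^{\Gal(\oF/\F)}\to 0.
\end{equation}
The \emph{strong integral Tate conjecture} asks that the cycle class map from $\CH^c(X)\otimes\Z_\ell$ to the middle group be onto. It can fail at both ends of (\ref{HS}). On the right, this goes back to the method of Atiyah and Hirzebruch \cite{AH} (see \cite{CTS,PY,Be}). Elements of the left-hand group are said to be \emph{geometrically trivial}, and non-algebraic ones were found by Scavia and Suzuki \cite{SS1} and by Benoist \cite[Theorem 1.4]{Be}. In these last examples, the cohomology of $\oX$ has torsion and the obstruction is a Steenrod operation. One would like to know whether geometrically trivial classes are algebraic when no such obstruction is present.

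If $H^{2c-1}(\oX,\Z_\ell)$ comes from curves by correspondences, they are, by Lang's theorem. Otherwise, one needs more and more cycles that are not algebraically trivial as $\F$ grows. Schoen \cite{Sc1,Sc2} found such cycles on some special threefolds. He also showed that the Tate conjecture provides them over $\oF$ in dimension $\leq4$, for $p>2$ and almost all $\ell$. Scavia and Suzuki \cite[Theorem 1.1]{SS2} recently proved the strong integral Tate conjecture for codimension $2$ cycles on the cube of the Fermat cubic curve (for $\ell>3$ when $p\equiv1\bmod 3$). In these unconditional results, the cycles are divisors on surfaces. Our main theorem places no restriction on the dimension or the codimension of the cycles.

\begin{thm}[Theorem \ref{main}]
\label{mainintro}
Let $m$ be prime to $p$. Let $X$ be a variety over $\F$ such that $\oX$ is a product of Fermat hypersurfaces of degrees dividing $m$. Fix $c\geq1$.
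\begin{enumerate}[(i)]
\item If $\ell\nmid m$, all geometrically trivial classes in $H^{2c}(X,\Z_\ell(c))$ are algebraic.
\item If $\ell\mid m$, they are algebraic after multiplication by a non-zero integer that depends only on $\oX$.
\end{enumerate}
\end{thm}

\begin{cor}[Corollary \ref{diag}]
Let $X=\{\sum_i c_ix_i^m=0\}$ be a smooth diagonal hypersurface of odd dimension over $\F$, with $p\nmid m$. For all $\ell\nmid pm$ and all $c$, the cycle class map $\CH^c(X)\otimes\Z_\ell\to H^{2c}(X,\Z_\ell(c))$ is onto.
\end{cor}

\subsection{Applications}

\subsubsection{}
Over $\oF$, the integer appearing in Theorem \ref{mainintro} (ii) plays no role.

\begin{thm}[Theorem \ref{AJ}]
\label{AJintro}
Let $\oX$ be a product of Fermat hypersurfaces over $\oF$. The following assertions hold for every prime $\ell\neq p$.
\begin{enumerate}[(i)]
\item The Abel--Jacobi map $\CH^c(\oX)_{\hom}\otimes\Z_\ell\to H^{2c-1}(\oX,\Z_\ell(c))\otimes\Q_\ell/\Z_\ell$ is onto for all $c$.
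\item Every class in $H^i(\oX,\Q_\ell/\Z_\ell)$ vanishes outside of a closed subset of codimension $\geq\lfloor\frac{i-1}2\rfloor$.
\item The map $H^i(\oX,\Z/\ell^e)\to H^i(\oF(\oX),\Z/\ell^e)$ is zero for all $i\geq3$ and $e\geq1$.
\end{enumerate}
\end{thm}

Assertion (ii) is false with $\Q_\ell$ coefficients, as the slopes of Frobenius show. Assertion (iii) is false in characteristic $0$, by work of Bloch and Esnault \cite{BE}.

\subsubsection{}
The rational Tate conjecture for abelian varieties over finite fields follows from the recent preprint \cite{OAI} and a theorem of Milne \cite{Mi1} (see \cite[Theorem 3.1]{Mi2}). None of the results above depend on it. It allows us to control both ends of (\ref{HS}), for a larger class of varieties. We say that $X$ is of \emph{cyclotomic type} if $\oX$ is a product of Fermat hypersurfaces and of abelian varieties whose Frobenius eigenvalues, over some finite field, lie in $\Q^{\ab}$.

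\begin{thm}[Theorem \ref{cyclo}]
\label{cyclointro}
Let $X$ be a variety of cyclotomic type over $\F$. There exists $N\geq1$ which kills the cokernel of $\CH^c(X_{\F'})\otimes\Z_\ell\to H^{2c}(X_{\F'},\Z_\ell(c))$ for all $c$, all $\ell\neq p$ and all finite extensions $\F'$ of $\F$.
\end{thm}

Theorem \ref{AJintro} then holds for these varieties too. Our method does not reach arbitrary abelian varieties, and we prove nothing at the prime $p$.

\subsection{Strategy of the proof}

Following Schoen, we look for cycles in the fibers of a family over a curve, and we use the \v{C}ebotarev theorem to see that there are enough of them. This requires algebraic Tate classes in fibers of large dimension.

We take the family $\{x_1\cdots x_n=t\}$ underlying a Kloosterman sheaf of odd rank $n$. In Section \ref{secKl}, we show that the determinant of this sheaf is generated, integrally, by the class of a flag variety. This is an elementary and integral form of a part of the construction of Heinloth, Ng\^o and Yun \cite{HNY}. When $t^Q=-t$ for a suitable power $Q$ of $p$, we contract this class with graphs of Frobenius maps and obtain a cycle in the fiber over $t$. (Xiao and Zhu \cite{XZ} combine geometric Satake and Frobenius in a related way, on Shimura varieties.) The \v{C}ebotarev argument is carried out in Section \ref{secCeb}. It applies to products of Gauss sums of a special shape. In Section \ref{secGauss}, we show that any product of an odd number of Gauss sums can be brought to this shape by algebraic correspondences. The theorems are proved in Section \ref{secFermat}.

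\subsection{Conventions}
\label{conv}
Cohomology is \'etale cohomology. Fermat hypersurfaces have dimension $\geq1$ and degree prime to $p$. Frobenius elements are geometric. If $H$ is a Galois module of finite type over $\Z_\ell$, then $H^1(\F,H)$ is the module of Frobenius coinvariants. It is thus right exact in $H$, and corestriction maps are onto.

We let $\cO$ be the ring of integers of a finite extension $E$ of $\Q_\ell$ containing all the roots of unity that we need, and $\kappa$ its residue field. A class is algebraic with $\Z_\ell$ coefficients if and only if it is so with $\cO$ coefficients.

Fix a non-trivial character $\psi$ of $\F_p$, with Artin--Schreier sheaf $\cL_\psi$. Identify $\Z_{(p)}/\Z$ with the group of finite order characters of $\varprojlim\mu_M(\oF)$. Each $a\in\Z_{(p)}/\Z$ gives a Kummer sheaf $\cK_a$ on $\Gm$, defined over any field containing $\mu_M$ if $Ma=0$. We set $\cL_a:=\cL_\psi\otimes\cK_a$. For $\ba=(a_1,\dots,a_n)$, we let $\cL_\ba$ be the sheaf $\cL_{a_1}\boxtimes\dots\boxtimes\cL_{a_n}$ on $\Gm^n$.

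\section{Algebraic classes in the fibers of Kloosterman sheaves}
\label{secKl}

After preliminaries in \S\S\ref{partwisted}--\ref{parKl}, we introduce a variety of chains of lattices in \S\ref{parlattices}, and use it in \S\ref{pardet} to represent the determinant of a Kloosterman sheaf by a cycle. The output of this section is Proposition \ref{Tateclass}.

\subsection{Algebraic classes with twisted coefficients}
\label{partwisted}

Let $U$ be a smooth variety over a finite field or over $\oF$. Let $\cN$ be a lisse sheaf of free $\cO$-modules of rank $1$ on $U$, with finite monodromy. We call a class in $H^{2c}(U,\cN(c))$ \emph{algebraic} if it is a sum of classes $\nu_*(\cl(y)\cdot\theta)$, where $\nu:U'\to U$ is finite \'etale, $y\in\CH^c(U')$ and $\theta\in H^0(U',\nu^*\cN)$. This is the usual notion if $\cN=\cO$. Algebraic classes are clearly stable under pull-backs and products.

If $U'$ is connected and $\theta\neq0$, then $\nu$ factors through the cover defined by the kernel of the monodromy of $\cN$, so this single cover suffices. It follows that algebraic classes on an open subset of $U$ extend to algebraic classes on $U$. It also follows that the pushforward by a proper morphism $f:U_1\to U$ of smooth varieties sends algebraic classes with coefficients in $f^*\cN$ to algebraic classes.

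\subsection{Kloosterman sheaves}
\label{parKl}

In Sections \ref{secKl} and \ref{secCeb}, we fix an odd integer $n=2h+1\geq3$ and a family $\boldsymbol\alpha=(\alpha_j)_{j\in\Z/n}$ of elements of $\Z_{(p)}/\Z$ such that
\begin{equation}
\label{sym}
\alpha_0=0\quad\textrm{and}\quad\alpha_{-j}=-\alpha_j.
\end{equation}
We work over a finite field $\F$ over which $\cL:=\cL_{\boldsymbol\alpha}$ is defined. Set $T:=\Gm$. Let $\pi:\Gm^n\to T$ be the product of the coordinates, and let $Y_t$ be its fiber over $t$.

We will use the following results of Deligne and Katz (\cite[\S7]{De1}, \cite[Theorem 4.1.1 and Chapter 5]{Ka}). The map $\RR\pi_!\cL\to\RR\pi_*\cL$ is an isomorphism, and these complexes are concentrated in degree $2h$. The sheaf
$$\cV:=\RR^{2h}\pi_!\cL(h)$$
is lisse and free of rank $n$ over $\cO$. At $\infty$, it is totally wild with Swan conductor $1$, so $\cV\otimes E$ is geometrically absolutely irreducible. The same holds for $\cL^{-1}$. By Poincar\'e duality, the stalk of $\cV$ at $t$ and its dual are
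$$V_t=H^{2h}_c(\oY_t,\cL(h))=H^{2h}(\oY_t,\cL(h)),\quad V_t^\vee=H^{2h}_c(\oY_t,\cL^{-1}(h))=H^{2h}(\oY_t,\cL^{-1}(h)).$$

\subsection{Chains of lattices}
\label{parlattices}

Over a field $k\supset\F$, set $\Omega:=k[s,s^{-1}]$ and $z:=s^n$. A \emph{lattice} of colength $d$ is a $k[z,z^{-1}]$-submodule $L\subset\Omega$ of codimension $d$. It is \emph{good} if any $d$ consecutive powers of $s$ form a basis of $\Omega/L$. In this case, for each $j\in\Z$, it contains a unique element of the form
\begin{equation}
\label{gj}
s^{j+d}-a_js^{j+d-1}+\dots+(-1)^db_js^j.
\end{equation}
One has $b_j\neq0$, and $a_j$ and $b_j$ depend only on $j$ modulo $n$. Set $w:=\sum_{j\in\Z/n}a_j$.

Let $\cX$ be the variety of good lattices of colength $n$, endowed with the sheaf $\cM:=w^*\cL_\psi\otimes\bigotimes_jb_j^*\cK_{\alpha_j}$. Let $\wX$ be the variety of chains $\Omega=L_0\supset L_1\supset\dots\supset L_n$, where $L_i$ is a lattice of colength $i$ and $L_n$ is good. Let $\mu:\wX\to\cX$ be the projection. We still write $\cM$ for $\mu^*\cM$. The scalars by which $z$ acts on the $L_{i-1}/L_i$ define a map $\tau:\wX\to T^n$, and $\wX$ is open in a tower of $n$ projective bundles over $T^n$ with fiber $\P^{n-1}$.

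For $x\in\Gm^n$, define a $k[z,z^{-1}]$-linear injection $\iota_x:\Omega\to\Omega$ by $\iota_x(s^j)=s^{j+1}-x_js^j$. The good lattices of colength $1$ are the $\iota_x(\Omega)$, and $z$ acts on $\Omega/\iota_x(\Omega)$ by $\pi(x)$. The map $\iota_x$ keeps the lowest degree of an element and raises its top degree by $1$. Hence $L$ is good if and only if $\iota_x(L)$ is. Moreover, passing from $L$ to $\iota_x(L)$ adds $\sum_jx_j$ to $w$ and multiplies $b_j$ by $x_j$. The formula $L_i=\iota_{x^{(1)}}\cdots\iota_{x^{(i)}}(\Omega)$ therefore identifies $(\Gm^n)^n$ with the open subset of $\wX$ where all the $L_i$ are good. On this subset, $\tau=\pi^n$ and $\cM=\cL^{\boxtimes n}$.

The next lemma plays the role of the cleanness of the automorphic sheaf in \cite{HNY}.

\begin{lem}
\label{clean}
The inclusion $(\Gm^n)^n\subset\wX$ induces isomorphisms
$$\cV^{\boxtimes n}[-2nh]\simeq\RR\tau_!\cM(nh)\quad\textrm{and}\quad(\cV^\vee)^{\boxtimes n}[-2nh]\simeq\RR\tau_!\cM^{-1}(nh).$$
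\end{lem}

\begin{proof}
Stratify the complement by the least $i$ such that $L_i$ is not good. Over an algebraically closed field, fix $L_1,\dots,L_i$ and the value of $\tau$, and let $B\subset\wX$ be the variety of chains extending these data. It suffices to show that $H^*_c(B,\cM^{\pm1})=0$.

For $j\in\Z$, choose $f_j\in L_i$ with top term $s^j$ whose lowest degree $v(j)$ is as large as possible. We may assume that $f_{j+n}=zf_j$. The function $v$ is injective: if $j'<j$ and $v(j')=v(j)$, subtracting a multiple of $f_{j'}$ from $f_j$ would contradict maximality. The $f_j$ form a basis of $L_i$, since cancelling the top term of an element of $L_i$ by means of some $f_j$ does not decrease its lowest degree.

If $v$ were increasing, one would have $v(j)=j-d$ for a constant $d$, and $L_i$ would be good of colength $d$. So there exists $j_0$ with $v(j_0-1)>v(j_0)$. For $\lambda\in\mathbf G_a$, define a $k[z,z^{-1}]$-linear automorphism $u_\lambda$ of $L_i$ by
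$$u_\lambda(f_j)=f_j+\lambda f_{j-1}\ \textrm{ if }j\equiv j_0\bmod n,\qquad u_\lambda(f_j)=f_j\ \textrm{ otherwise}.$$
As $v$ is injective, $u_\lambda$ changes neither the top term nor the lowest term of any element of $L_i$. If this element has top term $s^j$, then $u_\lambda$ adds $\lambda$ to the coefficient of $s^{j-1}$ when $j\equiv j_0$, and preserves it otherwise. Letting $u_\lambda$ act on $L_{i+1},\dots,L_n$, we get an action of $\mathbf G_a$ on $B$. In view of (\ref{gj}), it fixes the $b_j$ and sends $w$ to $w-\lambda$. Thus $B\simeq\A^1\times\{w=0\}$, and we conclude since $H^*_c(\A^1,\cL_\psi^{\pm1})=0$.
\end{proof}

\subsection{The determinant}
\label{pardet}

Set $\wX_t:=\tau^{-1}(t,\dots,t)$. It is smooth of dimension $2nh$. The lattice $(z-t)\Omega$ is good, with $w=0$ and $b_j=t$. Its fiber $Z\subset\wX_t$ is the variety of complete flags in $\Omega/(z-t)\Omega$, of dimension $nh$. As $\sum_j\alpha_j=0$, the sheaf $\cM|_Z$ is trivial. By Lemma \ref{clean}, the compactly supported class of $Z$ is an element $\delta\in V_t^{\otimes n}$, and integration over $Z$ defines linear forms $\rho:V_t^{\otimes n}\to\cO$ and $\rho':(V_t^\vee)^{\otimes n}\to\cO$. The form $\rho'$ is the pairing with $\delta$.

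\begin{prop}
\label{det}
If $(v_j)$ is a basis of $V_t$, then $\delta=u\sum_{\sigma\in\kS_n}\mathrm{sgn}(\sigma)\,v_{\sigma(1)}\otimes\dots\otimes v_{\sigma(n)}$ for a unit $u\in\cO^*$. Moreover, the sheaf $\det\cV$ is trivial.
\end{prop}

\begin{proof}
We first show that $\rho$ is alternating, working over $\oF$ with coefficients in $E$. Recall from Springer theory \cite{Lu,BM} that $\kS_n$ acts on the direct image of the constant sheaf by the Grothendieck--Springer map of $\GL_n$, extending the action by deck transformations over the regular semisimple locus. Over the matrices whose only eigenvalue is $t$, the sign component is supported at the scalar matrix, where it is the top cohomology of the flag variety.

The map $\mu$ is the pull-back of the Grothendieck--Springer map by $L\mapsto(\Omega/L,z)$. So $\kS_n$ acts on $\cM\otimes\RR\mu_*E$. By Lemma \ref{clean}, it acts on $\varpi_*\cV^{\boxtimes n}$, where $\varpi:T^n\to T^n/\kS_n$ is the quotient map. Over the locus where the coordinates are distinct, this action comes from an equivariant structure on the irreducible sheaf $\cV^{\boxtimes n}$. By Schur's lemma, it is there the permutation action twisted by a character $\epsilon$ of $\kS_n$. This remains true everywhere, because $\varpi_*\cV^{\boxtimes n}$ has no non-zero local section supported on a proper closed subset.

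Now take the stalk at the image of $(t,\dots,t)$. The only point of $\cX$ at which $z$ is the scalar $t$ is $(z-t)\Omega$. Hence the sign component of $V_t^{\otimes n}\otimes E$ for the Springer action has dimension $1$, and $\rho$ is the projection onto it. This component is $\bigwedge^n(V_t\otimes E)$ if $\epsilon$ is trivial, and $\mathrm{Sym}^n(V_t\otimes E)$ otherwise. So $\epsilon$ is trivial and $\rho$ is alternating. For the same reason, so are $\rho'$ and $\delta$. Thus $\delta$ has the required form for some $u\in\cO$, and $\rho$ is $u'$ times the determinant in the basis $(v_j)$, for some $u'\in\cO$.

The number $\rho(\delta)=uu'\,n!$ is the degree of the top Chern class of the normal bundle of $Z$. Set $\xi_i:=c_1(L_{i-1}/L_i)$. The tangent bundles of $\wX_t$ and of $Z$ are successive extensions of the bundles $\mathrm{Hom}(L_i/(z-t)L_{i-1},L_{i-1}/L_i)$ and $\mathrm{Hom}(L_i/L_n,L_{i-1}/L_i)$ respectively. On $Z$, one has $L_n/(z-t)L_{i-1}\simeq L_0/L_{i-1}$. The Chern roots of the normal bundle are therefore the $\xi_i-\xi_j$ for $j<i$, which are the opposites of those of $T_Z$. As $Z$ has Euler characteristic $n!$, we get $uu'=\pm1$. Finally, when $t$ varies, $\rho$ defines an isomorphism $\det\cV\simeq\cO$.
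\end{proof}

\subsection{Contraction with Frobenius}

Let $k$ be a finite extension of $\F$ and fix $t\in k^*$. Let $\phi$ be the Frobenius of $k$ acting on $V_t$, so that $H^{2h}(Y_t,\cL(h))=V_t^{\phi}$.

\begin{lem}
\label{contract}
Let $\gamma\in H^{4h^2}(Y_t^{2h},(\cL^{-1})^{\boxtimes2h}(2h^2))$ be an algebraic class, viewed as a linear form on $V_t^{\otimes2h}$. Then $(\mathrm{id}\otimes\gamma)(\delta)\in H^{2h}(Y_t,\cL(h))$ is algebraic.
\end{lem}

\begin{proof}
The lattice $L_1$ defines a map $p_1:\wX_t\to\P^{n-1}$, and $Y_t$ is open in $\P^{n-1}$. Set $U:=p_1^{-1}(Y_t)$. The class $1\times\gamma$ on $Y_t^n$ extends to an algebraic class $\gamma'$ on $U$ with coefficients in $p_1^*\cL\otimes\cM^{-1}$. The map $p_1:Z\cap U\to Y_t$ is smooth and projective of relative dimension $h(2h-1)$, and $\cM|_Z$ is trivial. So $y:=p_{1*}(\gamma'|_{Z\cap U})$ is an algebraic class in $H^{2h}(Y_t,\cL(h))$.

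To identify $y$, work over $\oF$. View $v\in V_t^\vee$ as a class on $\P^{n-1}$ with coefficients in the extension by zero of $\cL^{-1}$. Then $p_1^*v\cdot\gamma'$ defines a class $\omega\in H^{2nh}(\wX_t,\cM^{-1}(nh))$ whose restriction to $Y_t^n$ is $v\times\gamma$. The projection formula gives $\langle y,v\rangle=\int_Z\omega$. Since the class of $Z$ comes from the compactly supported class $\delta$ on $Y_t^n$, this integral is $\langle\delta,v\otimes\gamma\rangle$.
\end{proof}

\begin{prop}
\label{Tateclass}
Assume that $\ell\nmid n$, that $t^Q=-t$ for a power $Q\geq1$ of $|\F|$, and that $\phi$ has characteristic polynomial $X^n-1$ on $V_t\otimes\kappa$. Then there is an algebraic class in $H^{2h}(Y_t,\cL(h))$ whose image in $V_t\otimes\kappa$ is non-zero.
\end{prop}

\begin{proof}
Define $f:Y_t\to Y_t$ by $f(x)_j:=-x_{-j}^Q$. It is a finite universal homeomorphism, and $f^*\cL\simeq\cL^{-1}$ by (\ref{sym}). Its graph defines an algebraic class on $Y_t^2$ with coefficients in $\cL^{-1}\boxtimes\cL^{-1}$. The associated bilinear form on $V_t$ is $B(v,v')=\langle v,f^*v'\rangle$. It is perfect and $\phi$-invariant. Composing $f$ with powers of the Frobenius endomorphism of $Y_t$, we see that the forms $B(v,P(\phi)v')$ come from algebraic classes for all $P\in\cO[X]$.

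Let $\zeta\in\kappa$ be a primitive $n$-th root of unity. By Hensel's lemma, $V_t$ has a basis $(v_j)_{j\in\Z/n}$ of eigenvectors of $\phi$ whose eigenvalues reduce to the $\zeta^j$, and the corresponding projectors lie in $\cO[\phi]$. By invariance, $B(v_i,v_j)=0$ unless $i+j=0$. As $B$ is perfect, the $B(v_{-j},v_j)$ are units. So the forms $v_{-j}^\vee\otimes v_j^\vee$ come from algebraic classes. Apply Lemma \ref{contract} to their product for $1\leq j\leq h$. By Proposition \ref{det}, the resulting class is $\pm uv_0$.
\end{proof}

\section{Geometrically trivial classes on tori}
\label{secCeb}

We now push the classes of Proposition \ref{Tateclass} forward to $\Gm^n$. The method is that of Schoen \cite{Sc1,Sc2}, in the form based on cocycles given in \cite[\S3]{SS2}. The additional difficulty is the constraint $t^Q=-t$.

\begin{prop}
\label{torus}
Let $\chi\in\Z_{(p)}/\Z$ have odd order $R$, where $R$ has a prime factor other than $\ell$. Assume that $n$ is prime to $p\ell R$. Set $\ba:=(\chi+\alpha_j)_{j\in\Z/n}$. Over any finite field $\F$ over which $\cL$ and $\cK_\chi$ are defined, the image of
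$$H_c^{n+1}(\Gm^n,\cL_\ba(h+1))\to H^{n+1}(\Gm^n,\cL_\ba(h+1))$$
consists of algebraic classes.
\end{prop}

\begin{proof}
We argue in three steps.

\begin{Step}
Duality.
\end{Step}

Set $\cW:=\cV\otimes\cK_\chi$. Since $\cL_\ba=\cL\otimes\pi^*\cK_\chi$, the map of the statement is $H^2_c(T,\cW(1))\to H^2(T,\cW(1))$. For a closed point $t\in T$, the pushforward from $Y_t$ to $\Gm^n$ is its composition with the Gysin map $H^0(t,\cW)\to H^2_c(T,\cW(1))$. So it suffices to show that the images of the algebraic classes $y\in H^0(t,\cW)=H^{2h}(Y_t,\cL_\ba(h))$ generate $H^2_c(T,\cW(1))$. By Nakayama's lemma, it is enough that they span $H^2_c(T,\cW\otimes\kappa(1))$.

Let $\Pi$ be the arithmetic fundamental group of $T$, and let $V$ and $W$ be the representations of $\Pi$ attached to $\cV\otimes\kappa$ and $\cW\otimes\kappa$. By Poincar\'e duality over $\F$, the dual of $H^2_c(T,\cW\otimes\kappa(1))$ is $H^1(\Pi,W^\vee)$. By the projection formula, the pairing of a cocycle $\eta$ with the image of $y$ is $\pm\langle\eta(\phi_t),y\rangle$, where $\phi_t\in\Pi$ is a Frobenius element at $t$. We fix a cocycle $\eta$ with non-zero class, and we look for $t$ and an algebraic class $y$ such that $\langle\eta(\phi_t),y\rangle\neq0$.

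\begin{Step}
The monodromy at infinity.
\end{Step}

Let $I\subset\Pi$ be an inertia group at $\infty$, with wild subgroup $P$. Let $\sigma$ generate a complement to $P$ in $I$. By \cite[Proposition 1.14]{Ka}, a totally wild representation of $I$ with Swan conductor $1$ and rank $n$ prime to $p$ is induced from a character of the subgroup of index $n$. Thus $P$ acts on $\cV$ through the $n$ distinct characters attached to the $\cL_\psi(\lambda\zeta t^{1/n})$, for some $\lambda\in\oF^*$ and all $\zeta\in\mu_n(\oF)$, and $\sigma$ permutes their eigenlines cyclically. These characters remain distinct over $\kappa$, so $V$ and $W$ are irreducible. As $\det\cV$ is trivial and $n$ is odd, $\sigma$ has characteristic polynomial $X^n-1$ on $V$. We deduce the following facts.
\begin{enumerate}[(a)]
\item The element $\sigma^R$ acts trivially on $\cK_\chi$ and has characteristic polynomial $X^n-1$ on $V$. We let $v\in W$ span its fixed line.
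\item The element $\sigma^n$ acts trivially on $V$. It acts on $W$ by a scalar, which is not $1$ because $R$ is prime to $n$ and is not a power of $\ell$.
\end{enumerate}

If $p$ is odd, $\Pi$ has index $2$ in the fundamental group $\Pi^+$ of $T/\{\pm1\}$. We then choose $\sigma=\sigma_+^2$, where $\sigma_+$ generates a complement to $P$ in the inertia group of $\Pi^+$, and we set $g:=\sigma_+^R$. One has $g^2=\sigma^R$, and $g\notin\Pi$ because $R$ is odd. Let $W'$ be the conjugate of $W$ by $g$. The characters of $P$ in $W'$ are attached to the $\cL_\psi(-\lambda\zeta t^{1/n})$. As $-1\notin\mu_n(\oF)$, we get:
\begin{enumerate}[(a)]
\setcounter{enumi}{2}
\item If $p$ is odd, the irreducible representations $W$ and $W'$ are not isomorphic.
\end{enumerate}

\begin{Step}
The choice of $t$.
\end{Step}

Assume first that $p$ is odd. Let $\Delta_0\subset\Pi$ be the subgroup acting trivially on $V$ and on $\cK_\chi$, and set $\Delta:=\Delta_0\cap g^{-1}\Delta_0g$. It is open and normal in $\Pi^+$. By (b), and since $\sigma$ commutes with $g$, the element $\sigma^n$ is central in $\Pi/\Delta$ and acts on $W^\vee$ by a non-trivial scalar. Hence $H^1(\Pi/\Delta,W^\vee)=0$, and $\eta$ restricts to a non-zero $\Pi$-equivariant homomorphism $\Delta\to W^\vee$. By (c), the pairs $(\eta(\nu),\eta(g\nu g^{-1}))$ for $\nu\in\Delta$ span $W^\vee\oplus W'^\vee$. Since
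$$\eta((\nu g)^2)=\eta(\nu)+\eta(g\nu g^{-1})+\eta(\sigma^R),$$
the function $\nu\mapsto\langle\eta((\nu g)^2),v\rangle$ is not constant on $\Delta$. Choose $\nu$ where it does not vanish.

Let $\Delta'\subset\Delta$ be an open normal subgroup of $\Pi^+$ on which $\eta$ vanishes. By the \v{C}ebotarev theorem, some closed point of $T/\{\pm1\}$ has Frobenius $\nu g$ modulo $\Delta'$. Let $Q$ be the cardinality of its residue field. As $\nu g\notin\Pi$, this point is inert in $T$. The point $t$ above it satisfies $t^Q=-t$ and $\phi_t\equiv(\nu g)^2$ modulo $\Delta'$. In particular, $\phi_t\equiv\sigma^R$ modulo $\Delta$. By (a), the sheaf $\cK_\chi$ is trivial on $t$ and Proposition \ref{Tateclass} applies. It gives an algebraic class $y\in H^0(t,\cW)$ whose image in $W$ is non-zero and fixed by $\sigma^R$. This image is a non-zero multiple of $v$, so $\langle\eta(\phi_t),y\rangle\neq0$.

If $p=2$, the condition $t^Q=-t$ holds with $Q=1$. As above, $\eta(\Delta_0)$ spans $W^\vee$. We choose $\nu\in\Delta_0$ with $\langle\eta(\nu\sigma^R),v\rangle\neq0$ and a point $t$ with $\phi_t$ close to $\nu\sigma^R$, and we conclude in the same way.
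\end{proof}

\section{Motives of Gauss sums}
\label{secGauss}

In \S\ref{parlines} and \S\ref{parAS}, we transfer Proposition \ref{torus} to projective varieties. In \S\ref{parrel}, we lift some classical identities between Gauss sums to correspondences. In \S\ref{parcomb}, we show that these identities reduce everything to Proposition \ref{torus}.

In \S\S\ref{parlines}--\ref{parrel}, we fix an integer $M$ prime to $p$ and we set $\Lambda:=\cO[\frac1M]$, which is either $\cO$ or $E$. The elements of $\Z_{(p)}/\Z$ considered there are non-zero and killed by $M$. Varieties are over $\oF$ unless stated otherwise, and we omit Tate twists over $\oF$.

\subsection{Lines}
\label{parlines}

Let $X$ be a smooth projective variety with torsion-free $\ell$-adic cohomology. A \emph{line} is a rank $1$ submodule $L\subset H^i(X,\cO)$ that is stable under an open subgroup of the Galois group. We write $L\rightsquigarrow L'$ if an algebraic correspondence with coefficients in $\Lambda$ maps $L_\Lambda$ onto $L'_\Lambda$, and $L\sim L'$ if also $L'\rightsquigarrow L$. These relations are compatible with tensor products. We let $\un$ be the cohomology of a point.

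A line $L\subset H^{2c-1}(X,\cO)$ is \emph{full} if there exist $j\geq0$ and a model of $X$ over a finite field $\F_0$ such that, for all finite extensions $\F$ of $\F_0$, the image of $M^jH^1(\F,L(c))$ in $H^{2c}(X_\F,\cO(c))$ consists of algebraic classes. If $L\rightsquigarrow L'$, a correspondence with coefficients in $\cO$ maps $L$ isomorphically onto $\lambda L'$, where $\lambda$ divides a power of $M$. As (\ref{HS}) is compatible with correspondences, we get:
\begin{equation}
\label{transfer}
\textrm{if $L$ is full and $L\rightsquigarrow L'$, then $L'$ is full.}
\end{equation}

\subsection{Artin--Schreier curves}
\label{parAS}

Let $C=C_M$ be the smooth projective model of the curve $y^p-y=x^M$. The function $x^M$ makes an open subset $C^\circ\subset C$ a torsor over $\Gm$ under $G:=\F_p\times\mu_M$, on which $\cL_a$ is trivial. Let $\theta_a$ be the character by which $G$ acts on the classes pulled back from $H^*(\Gm,\cL_a)$. Set $\varepsilon_a:=\sum_{g\in G}\theta_a(g)^{-1}g^*$, and let $L(a)\subset H^1(C,\cO)$ be the $\theta_a$-eigenmodule. It is a line, on which Frobenius acts by a Gauss sum $g(a)$ (see \cite[\S4]{De1}). For $\ba=(a_1,\dots,a_n)$, set $L(\ba):=\bigotimes_iL(a_i)\subset H^n(C^n,\cO)$ and $\varepsilon_\ba:=\bigotimes_i\varepsilon_{a_i}$. The operator $\varepsilon_\ba$ acts on $L(\ba)$ by $(pM)^n$.

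The group $\mu_M$ fixes $\partial:=C\setminus C^\circ$ pointwise. As $a_i\neq0$, the operator $\varepsilon_{a_i}$ kills the cohomology of the stratum $(C^\circ)^{i-1}\times\partial\times C^{n-i}$, with or without compact supports. So $\varepsilon_\ba$ kills the cohomology of the boundary $C^n\setminus(C^\circ)^n$, as well as the cohomology of $C^n$ with support in this boundary. This also holds over finite fields containing $\mu_M$. In particular,
$$L(\ba)_\Lambda=H^n_c(\Gm^n,\cL_\ba)_\Lambda=H^n(\Gm^n,\cL_\ba)_\Lambda.$$

\begin{lem}
\label{boundary}
\begin{enumerate}[(i)]
\item If $\ba$ is as in Proposition \ref{torus}, then $L(\ba)$ is full.
\item If $n$ is even and an algebraic class generates $H^n(\Gm^n,\cL_\ba)_\Lambda$, then $\un\rightsquigarrow L(\ba)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\nu:(C^\circ)^n\to\Gm^n$ be the cover. For (i), take $\xi\in H^{n+1}(C^n_\F,\cO(h+1))$. The class $\varepsilon_\ba\xi$ comes from a compactly supported class on $(C^\circ)^n$. By Proposition \ref{torus}, its pushforward by $\nu$, with coefficients in $\cL_\ba$, is algebraic. Since $\nu^*\nu_*=\varepsilon_\ba$, the restriction of $\varepsilon_\ba^2\xi$ to $(C^\circ)^n$ is algebraic. So $\varepsilon_\ba^2\xi$ is algebraic up to a class supported on the boundary, and $\varepsilon_\ba^3\xi$ is algebraic. This proves (i). The same argument over $\oF$, with coefficients in $\Lambda$, proves (ii).
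\end{proof}

\subsection{Relations}
\label{parrel}

With rational coefficients, relations of the kind proved here are known (see \cite{SK,Ao,OY}). We give proofs because we need to control denominators.

Let $X$ be the Fermat hypersurface of dimension $d$ and degree $m$, where $m\mid M$. The module $H^*(X,\Lambda)$ is the direct sum of the span of the powers of the hyperplane class and of eigenlines $L_X(\ba)_\Lambda\subset H^d(X,\Lambda)$ for the action of $\mu_m^{d+2}$. They are indexed by the tuples $\ba=(a_0,\dots,a_{d+1})$ of non-zero elements of $\frac1m\Z/\Z$ with sum $0$ (see \cite{SK}, \cite[\S7]{De2}).

Poincar\'e duality shows that $L_X(\ba)\otimes L_X(-\ba)\sim\un$. Combined with an automorphism of $C$ lifting $y\mapsto-y$, it also shows that $L(a)\otimes L(-a)\sim\un$. So the equivalence classes of tensor products of these lines form a group. To prove that two such products are equivalent, it suffices to prove the relation $\rightsquigarrow$ for them and for their inverses.

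\begin{lem}
\label{Jacobi}
One has $L_X(\ba)\sim L(\ba)$.
\end{lem}

\begin{proof}
We use coefficients in $\Lambda$. Let $D$ be the hypersurface $\{\sum u_i=0\}$ in the torus $S:=\Gm^{d+2}/\Gm$. The sheaf $\boxtimes_i\cK_{a_i}$ descends to a non-trivial Kummer sheaf $\cK$ on $S$. The locus $X^\circ\subset X$ where no coordinate vanishes is finite \'etale over $D$, and $L_X(\ba)_\Lambda=H^d(D,\cK)$.

View $\Gm^{d+2}$ as the complement of the zero section in a line bundle $A\to S$. The sheaf $\cL_\ba$ extends to $A$, and it is the pull-back of $\cK$ over $D$. It has no cohomology on the zero section, because $\cK$ is non-trivial. It has none over $S\setminus D$, because $H^*(\A^1,\cL_\psi)=0$. Pull-back, Gysin map and restriction therefore give isomorphisms
$$H^d(D,\cK)\simeq H^d(A|_D,\cL_\ba)\simeq H^{d+2}(A,\cL_\ba)\simeq H^{d+2}(\Gm^{d+2},\cL_\ba).$$
Their composition is induced by a cycle on $X^\circ\times(C^\circ)^{d+2}$ that is finite over the second factor. Its closure, followed by $\varepsilon_\ba$, shows that $L_X(\ba)\rightsquigarrow L(\ba)$. The same applies to $-\ba$.
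\end{proof}

\begin{prop}
\label{relations}
The equivalence classes $[a]$ of the lines $L(a)$ satisfy the following relations, written additively. In the last two, $p$ is odd.
\begin{enumerate}[(R1)]
\item $[a]+[-a]=0$.
\item $[pa]=[a]$.
\item $\sum_{j=0}^{r-1}[a+\frac jr]=[ra]$ if $r\neq p$ is an odd prime and $ra\neq0$.
\item $[a]+[a+\frac12]=[2a]+[\frac12]$ if $2a\neq0$.
\item $[a]=[\frac12]$ if $p^ja=-a$ for some $j$.
\end{enumerate}
\end{prop}

\begin{proof}
We have already seen (R1). By Tate's theorem \cite{Ta}, all Galois-equivariant maps between the integral $H^1$ of two curves are induced by correspondences with $\ell$-adic integral coefficients. Two eigenlines in the $H^1$ of $C$ or of the Fermat curve of degree $M$ are thus equivalent if their Frobenius eigenvalues differ by a root of unity. This gives (R2), since $g(pa)=g(a)$. It gives (R5), since $g(a)^2$ and $g(\frac12)^2$ are then equal to $\pm|\F|$ over $\F$. By the Hasse--Davenport duplication formula, it also applies to the eigenlines of the Fermat curve indexed by $(a,a,-2a)$ and $(a,\frac12,-a-\frac12)$. With Lemma \ref{Jacobi}, this gives (R4).

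To prove (R3), we use Deligne's method of symmetric products, with coefficients in $\Lambda$. Set $\bb:=(a,a+\frac1r,\dots,a+\frac{r-1}r,-ra)$. By Lemma \ref{boundary} (ii) applied to $\pm\bb$, it suffices to show that $H^{r+1}(\Gm^{r+1},\cL_\bb)$ is generated by an algebraic class.

Let $\cN$ be the pull-back of $\cL_a$ by $y\mapsto y^r$. Then $H:=H^1_c(\Gm,\cN)=H^1(\Gm,\cN)$ is the direct sum of the $r$ modules $H^1(\Gm,\cL_{a+j/r})$. The elementary symmetric functions $e_1,\dots,e_r$ define a finite map $\nu:\Gm^r\to S:=\A^{r-1}\times\Gm$. One has $\cN^{\boxtimes r}=\nu^*\cN'$, where $\cN':=p_r^*\cL_\psi\otimes e_r^*\cK_{ra}$ and $p_r:=\sum y_i^r$. Write $r=2k+1$. Newton's formulas show that
$$p_r=re_r+\sum_{i=1}^ke_if_i,\quad\textrm{with }f_i=\pm re_{r-i}+(\textrm{a polynomial in }e_1,\dots,e_{r-i-1}).$$
So $e_1,\dots,e_k,f_1,\dots,f_k,re_r$ are coordinates on $S$. They identify $(S,\cN')$ with the product of $(\Gm,\cL_{ra})$ and of $k$ copies of $(\A^2,\cL_\psi(ef))$. The cohomology of the latter, with or without compact supports, is free of rank $1$, and the class of the line $\{e=0\}$ generates $H^2(\A^2,\cL_\psi(ef))$. By duality, the class of the antidiagonal generates $H^2(\Gm^2,\cL_{ra}\boxtimes\cL_{-ra})$. Hence $H^{r+1}(S\times\Gm,\cN'\boxtimes\cL_{-ra})$ is generated by an algebraic class $\xi$.

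The image of $\nu^*:H^r(S,\cN')\to H^{\otimes r}$ consists of antisymmetric tensors. We claim that $\nu^*$ is non-zero over the residue field of $\Lambda$. With these coefficients, $\cN'[r]\to\nu_*\nu^*\cN'[r]$ is a non-zero map of perverse sheaves with simple source. Its cone is therefore perverse, and has no $H^{-1}_c$ since $S$ is affine. So $\nu^*$ is injective on $H^r_c=H^r$, as claimed. It follows that $\nu^*$ sends a generator to the antisymmetrization of a basis of $H$. Pulling $\xi$ back by $\nu$ and pushing it forward by $y_i\mapsto y_i^r$, we thus obtain a generator of $H^{r+1}(\Gm^{r+1},\cL_\bb)$.
\end{proof}

\subsection{Reduction to Kloosterman sheaves}
\label{parcomb}

Let $\cA$ be either $\Z_{(p)}/\Z$ or its subgroup of elements of order prime to $\ell$. Let $\cG$ be the abelian group generated by symbols $[a]$ for $a\in\cA\setminus\{0\}$, subject to those relations (R1)--(R5) whose terms all lie in $\cA$. The parity of the number of terms defines a homomorphism $\cG\to\Z/2$.

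\begin{prop}
\label{comb}
Any odd element of $\cG$ can be written as
$$[\chi]+\sum_{j=1}^h\big([\chi+\alpha_j]+[\chi-\alpha_j]\big),$$
where $\chi\in\cA$ has odd order $R$, where $R$ has a prime factor other than $\ell$, where $\alpha_j\in\cA\setminus\{\pm\chi\}$, and where $2h+1\geq3$ is prime to $p\ell R$.
\end{prop}

\begin{proof}
By (R1), our element is a sum of symbols. All auxiliary primes below are chosen distinct from $2$, $p$ and $\ell$. Set $\chi:=\frac1R$, where $R$ is a sufficiently divisible odd integer with $\frac1R\in\cA$. Let $K\subset\cG$ be the submonoid generated by the elements $[\chi+\alpha]+[\chi-\alpha]$. Equivalently, $K$ is generated by the
\begin{equation}
\label{gen}
[b+2\chi]-[b]\quad\textrm{for }b\neq0,-2\chi.
\end{equation}
Let $U\subset K$ be generated by the elements (\ref{gen}) with $b\notin\Z\chi$. Their sum over a coset of $\Z\chi$ is zero, so $U$ is a group. As $2\chi$ generates $\Z\chi$, one has
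\begin{equation}
\label{shift}
[b+b']\equiv[b]\bmod U\quad\textrm{if }b\notin\Z\chi\textrm{ and }b'\in\Z\chi.
\end{equation}
We claim that a given symbol $[a]$ lies in $K':=K+\mathbb N[\chi]$ if $R$ is sufficiently divisible.

Suppose first that $a$ has odd order, so that $a=k\chi$ with $0<k<R$. If $k$ is odd, $[a]-[\chi]$ is the sum of the elements (\ref{gen}) for $b=\chi,3\chi,\dots,(k-2)\chi$, and $[a]\in K'$. If $k$ is even, the same argument shows that $[-a]\in K'$. Choose a prime $r\equiv-1\bmod R$. Then (R3), (\ref{shift}) and (R1) give
$$[a]=[-a]+\sum_{j=1}^{r-1}[-a+\tfrac jr]\equiv[-a]+\sum_{j=1}^{r-1}[\tfrac jr]=[-a]\bmod U.$$
So $[a]\in K'$ in this case too.

Suppose now that $a$ has even order, so that $p$ is odd. By (\ref{shift}), we may assume that this order is a power of $2$. If $p$ is not a square modulo a prime $r_0$, then $[\frac12]=[\frac1{r_0}]$ by (R5), so $[\frac12]\in K'$. As $2[\frac12]=0$, the group $U':=U+\Z[\frac12]$ is contained in $K'$. Let $2^e$ be the largest power of $2$ dividing $p-1$. Write $a=2^eb$, where $b$ has order $2^J$. For a prime $r\mid R$ and a non-zero multiple $b'$ of $b$, (R3) and (\ref{shift}) give
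\begin{equation}
\label{linear}
[rb']\equiv r[b']\bmod U.
\end{equation}
By Dirichlet's theorem, there are primes $r_1,r_2\equiv p\bmod 2^J$ with $\gcd(r_1-1,r_2-1)=2^e$. We may assume that they divide $R$. Then (R2) and (\ref{linear}) show that $2^e[b]\in U$. We may also assume that $R$ has a prime factor in every class of $(\Z/2^J)^*$. If $2b'\neq0$, then $b'+\frac12=rb'$ for such a prime $r$, so $[2b']\equiv(1+r)[b']\bmod U'$ by (R4) and (\ref{linear}). Applying this to $b'=b,2b,\dots,2^{e-1}b$ shows that $[a]$ is a multiple of $2^e[b]$ modulo $U'$. So $[a]\in U'$, and the claim is proved.

Since $2[\chi]\in K$ and all elements of $K$ are even, our odd element lies in $[\chi]+K$. It remains to adjust $h$. The group $\cA$ is divisible, so there exists $b\in\cA$ with $(p-1)b=2\chi$. The corresponding generator (\ref{gen}) is $[pb]-[b]=0$. Adding copies of it, we can make $2h+1$ equal to any large odd integer.
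\end{proof}

\section{Algebraic classes on Fermat varieties}
\label{secFermat}

We prove the main theorem in \S\ref{parmain}, extend it to varieties of cyclotomic type in \S\ref{parcyclo}, and pass to $\oF$ in \S\ref{parAJ}.

\subsection{Geometrically trivial classes are algebraic}
\label{parmain}

For later use, we allow Artin--Schreier curves as factors.

\begin{thm}
\label{main}
Let $m$ be prime to $p$. Let $\oX$ be a product of Fermat hypersurfaces of degrees dividing $m$ and of copies of $C_m$ over $\oF$. There is a power $N$ of $m$ with the following property. For every model $X$ of $\oX$ over a finite field $\F$, every $\ell\neq p$ and every geometrically trivial class $x\in H^{2c}(X,\Z_\ell(c))$, the class $Nx$ is algebraic.
\end{thm}

\begin{proof}
Fix $\ell$. We must find a multiplier that depends only on $\oX$ and $\ell$, and is prime to $\ell$ if $\ell\nmid m$. Let $\cA$ be $\Z_{(p)}/\Z$ if $\ell\mid m$, and its prime-to-$\ell$ part otherwise. Apply Proposition \ref{comb} to the finitely many tuples $\ba$ of non-zero elements of $\frac1m\Z/\Z$ whose length is odd and at most $3\dim\oX$. The resulting identities follow from finitely many of the relations (R1)--(R5). Choose a multiple $M$ of $m$, with $\frac1M\in\cA$, which kills all the elements of $\cA$ involved. By Proposition \ref{relations}, each of these lines $L(\ba)$ is equivalent to a line to which Lemma \ref{boundary} (i) applies. By (\ref{transfer}), they are all full.

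The module $H^1(C_m,\Lambda)$ is a direct sum of eigenlines, whose Frobenius eigenvalues are the $g(a)$ for $a\in\frac1m\Z/\Z\setminus\{0\}$, up to roots of unity. By Tate's theorem, they are equivalent to the corresponding $L(a)$. By the K\"unneth formula and Lemma \ref{Jacobi}, the module $H^{2c-1}(\oX,\Lambda)$ is therefore spanned by lines equivalent to some of the above $L(\ba)$. These lines are full, and their sum contains $M^jH^{2c-1}(\oX,\cO)$ for some $j$.

Consequently, a fixed power of $M$ has the required property for one model of $\oX$, over all the finite extensions of some finite field. Any other model becomes isomorphic to this one over a finite extension. Corestriction maps are onto on geometrically trivial classes (see \S\ref{conv}) and preserve algebraic classes, as noted in \cite[\S2]{SS2}. So the same power of $M$ works for all models. If $\ell\nmid m$, it is prime to $\ell$.
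\end{proof}

\begin{cor}
\label{diag}
Let $X$ be a smooth diagonal hypersurface of odd dimension and of degree $m$ prime to $p$ over $\F$. For all $\ell\nmid pm$ and all $c$, the cycle class map $\CH^c(X)\otimes\Z_\ell\to H^{2c}(X,\Z_\ell(c))$ is onto.
\end{cor}

\begin{proof}
As $\ell\nmid m$, the right-hand group of (\ref{HS}) is generated by a power of the hyperplane class. The left-hand group is algebraic by Theorem \ref{main}.
\end{proof}

\subsection{Varieties of cyclotomic type}
\label{parcyclo}

\begin{lem}
\label{Weil}
Let $\pi\in\Q^{\ab}$ be a Weil $q$-number of odd weight $i$. After replacing $(\pi,q)$ with $(\pi^k,q^k)$ for some $k\geq1$, it is the product of an odd number of Gauss sums $g(a)$ over $\F_q$ and of an integral power of $q$.
\end{lem}

\begin{proof}
Fix a valuation $v$ above $p$, and define a function on $\Gal(\Q^{\ab}/\Q)=\widehat\Z^*$ by $s_\pi(u):=v(u\pi)/v(q)-\frac i2$. It is odd and factors through $(\Z/m)^*/\langle p\rangle$ for some $m$ prime to $p$. By Kronecker's theorem, $s_\pi$ and $i$ determine $\pi$ up to a root of unity. By Stickelberger's theorem, if the identification of \S\ref{conv} is suitably normalized, the function $s_a$ attached to $g(a)$ sends $u$ to the average over $j$ of $\{p^jua\}-\frac12$. One has $s_{-a}=-s_a$ and $s_{1/(p+1)}=0$. So it suffices to show that $s_\pi$ lies in the group $\Sigma$ generated by the $s_a$.

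If $\theta$ is an odd primitive Dirichlet character modulo $m$ with $\theta(p)=1$, then $\sum_k\overline\theta(k)s_{k/m}=B_{1,\overline\theta}\,\theta$, and the Bernoulli number $B_{1,\overline\theta}$ is non-zero. Hence $s_\pi\in\Q\Sigma$. It remains to see that $\Sigma$ is divisible. Fix $a$ of order $m$, a prime $d$, and a power $q'>1$ of $p$ with $q'\equiv1\bmod m$. We use that $s_{q'b}=s_b$ and that $s_{rb}=\sum_js_{b+j/r}$.

If $d\mid m$, write $s_a=\sum_{d^kb=a}s_b$. For $k\gg0$, the cardinality of each orbit of $q'$ on the set of these $b$ is divisible by $d$. So $s_a\in d\Sigma$.

If $d\nmid m$, choose $j$ such that $q'$ has no $d^j$-th root in $\Q^{\ab}$. By the \v{C}ebotarev theorem, there is a prime $r\neq p$ with $r\equiv-1\bmod m$ and $r\equiv1\bmod d^{j+2}$, modulo which $q'$ is not a $d^j$-th power. The order of $q'$ modulo $r$ is divisible by $d^2$. Thus $-2s_a=\sum_{k=1}^{r-1}s_{a+k/r}\in d^2\Sigma$. As $\Sigma$ is torsion-free, $s_a\in d\Sigma$.
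\end{proof}

The next theorem uses the following consequence of \cite{OAI} and \cite{Mi1}, stated in \cite[Theorem 3.1]{Mi2}: on an abelian variety over a finite field, for all $\ell\neq p$, the $\Q_\ell$-Tate classes are algebraic, and homological and numerical equivalence agree. The same then holds for products of abelian varieties, curves and Fermat hypersurfaces, whose Chow motives are of abelian type \cite{SK}. Frobenius acts semisimply on their cohomology.

\begin{thm}
\label{cyclo}
Let $X$ be a variety of cyclotomic type over $\F$. There exists $N\geq1$ which kills the cokernel of $\CH^c(X_{\F'})\otimes\Z_\ell\to H^{2c}(X_{\F'},\Z_\ell(c))$ for all $c$, all $\ell\neq p$ and all finite extensions $\F'$ of $\F$.
\end{thm}

\begin{proof}
We first treat the left-hand side of (\ref{HS}). Fix a prime $\ell_0\neq p$. By Lemma \ref{Weil}, over a large finite field, each Frobenius eigenvalue on $H^{2c-1}(\oX,\Q_{\ell_0})$ appears in a Tate twist of the odd cohomology of a power of some curve $C_m$. By the Tate conjecture and semisimplicity, there are such powers $P_i$, and correspondences $\Gamma_i$ from $\oX$ to $P_i$ and $\Gamma_i'$ from $P_i$ to $\oX$, such that $\sum_i\Gamma_i'\Gamma_i$ is an automorphism of $H^{2c-1}(\oX,\Q_{\ell_0})$. By density, we may take them with coefficients in $\Q$, and then in $\Z$.

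The determinant $D\neq0$ of $\sum_i\Gamma_i'\Gamma_i$ on $H^{2c-1}(\oX,\Q_\ell)$ is rational and independent of $\ell$ by \cite[Theorem 2]{KM}. So the images of the $\Gamma'_i$ generate a submodule containing $D\cdot H^{2c-1}(\oX,\Z_\ell)$, for all $\ell$. Theorem \ref{main} applied to the $P_i$, together with \S\ref{conv}, gives a multiplier for geometrically trivial classes that is independent of $\ell$ and $\F'$.

For the right-hand side, choose cycles $y_i$ and $y'_j$ on $\oX$, of codimension $c$ and of dimension $c$ respectively, which form $\Q$-bases modulo numerical equivalence. Let them be defined over a finite extension $\F_1$ of $\F$, and set $D':=\det(y_i\cdot y'_j)\neq0$. The classes of the $y_i$ form a basis of the $\Q_\ell$-Tate classes, and the cohomology of $\oX$ is torsion-free. So $D'$ times any integral Tate class is a $\Z_\ell$-linear combination of them. Taking norms, we see that $D'[\F_1:\F]$ is a multiplier for the right-hand side of (\ref{HS}) over any $\F'$.
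\end{proof}

\subsection{Abel--Jacobi maps and coniveau}
\label{parAJ}

The $\ell$-adic Abel--Jacobi map of $\oX$ is the limit over $\F'$ of the cycle class maps on homologically trivial cycles. Its target is $\varinjlim H^1(\F',H^{2c-1}(\oX,\Z_\ell(c)))=H^{2c-1}(\oX,\Z_\ell(c))\otimes\Q_\ell/\Z_\ell$ (see \cite{Sc2}).

\begin{thm}
\label{AJ}
Let $\oX$ be as in Theorem \ref{main} or Theorem \ref{cyclo}, and let $\ell\neq p$ be a prime. Then assertions (i), (ii) and (iii) of Theorem \ref{AJintro} hold.
\end{thm}

\begin{proof}
Let $N$ be the integer given by the relevant theorem. The cokernel of the Abel--Jacobi map is divisible and killed by $N$. This proves (i).

We next show that torsion cycles suffice, by an argument going back to Soul\'e \cite{So}. Let $\Fr$ be the Frobenius endomorphism of a model $X$ over $\F$, and let $P_1$ be its characteristic polynomial on $H^{2c-1}$. By the Weil conjectures, there is a polynomial $P$ with integer coefficients such that $P(\Fr)$ is a non-zero integer $N'$ on $H^{2c-1}$ and vanishes in the other degrees. The motive of $X$ is of abelian type, so Kimura's nilpotence theorem \cite{Ki} shows that $(P_1P)^k(\Fr)=0$ as a correspondence with rational coefficients, for some $k$. Since $\Fr^{[\F':\F]}$ acts on $\CH^c(X_{\F'})$ by $|\F'|^c$, the operator $P_1(\Fr)$ is invertible on $\CH^c(X_{\F'})\otimes\Q$. So $P^k(\Fr)$ maps $\CH^c(X_{\F'})$ to its torsion subgroup. We deduce that $NN'^k$ times any geometrically trivial class is the class of a torsion cycle.

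For weight reasons, the boundary map identifies $H^{2c-1}(X_{\F'},\Q_\ell/\Z_\ell(c))$ with the group of geometrically trivial classes. A torsion cycle is already torsion in the Chow group of a closed subset $W$ of codimension $c-1$. Its class with support in $W$ is then torsion, hence is the boundary of an element of $H^{2c-1}_W(X_{\F'},\Q_\ell/\Z_\ell(c))$. As $H^{2c-1}(\oX,\Q_\ell/\Z_\ell)$ is divisible, passing to the limit over $\F'$ proves (ii) for odd $i$.

Now fix $x\in H^{2c}(\oX,\Q_\ell/\Z_\ell)$. Let $D$ be a Fermat curve of positive genus, and choose $a,b\in H^1(D,\Z_\ell)$ whose product has degree $1$. By the odd case applied to $\oX\times D$, the class $x\times a$ is supported in codimension $c$. So is $x\times(a\cdot b)$. Its pushforward $x$ is thus supported in codimension $c-1$, which completes the proof of (ii).

Finally, $H^i(\oF(\oX),\Z/\ell^e)$ injects in $H^i(\oF(\oX),\Q_\ell/\Z_\ell)$ by the norm residue theorem \cite{Vo}. So (iii) follows from (ii).
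\end{proof}

\begin{rem}
Let $r$ be the number of Frobenius eigenvalues on $H^{2c-1}(\oX,\Q_\ell)$, over $\F$, that are not divisible by $|\F|^{c-1}$ as algebraic integers. These eigenvalues do not appear in the part of the cohomology that comes from curves, and this part accounts for the Abel--Jacobi images of all algebraically trivial cycles. By Theorem \ref{AJ}, the Griffiths group of codimension $c$ cycles on $\oX$ therefore surjects onto $(\Q_\ell/\Z_\ell)^r$ for every $\ell\neq p$.
\end{rem}

\end{document}
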